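# Universality of Springer fiber components, and Kazhdan–Lusztig inner products for all shapes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the irreducible components of type A Springer fibers are cohomologically universal. Up to Tate twist, every simple constituent of the cohomology of every variety over $\mathbb Q$ occurs in the cohomology of a component. This happens already for nilpotents with $N^3=0$, where we also find components that are neither normal nor Cohen–Macaulay. None of this can happen when $N^2=0$. Nevertheless, for every shape, we prove that the inner products of Kazhdan–Lusztig basis vectors are Poincaré polynomials of canonical perverse sheaves on the Springer fiber.

## 1. Introduction

Let $N$ be a nilpotent endomorphism of a complex vector space $V$, whose Jordan blocks are the rows of a Young diagram $\lambda$. The Springer fiber $\mathcal B_\lambda$ is the variety of complete $N$-stable flags. It has an affine paving, and its irreducible components have equal dimension and are indexed by standard tableaux [Spa]. We take $N$ in Jordan form, so that the components are defined over $\mathbb Q$. We write $(m^r)$ for the rectangle with $r$ rows and $m$ columns.

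Fung [Fu, §8] raised two problems. What is the topology of the components and their intersections for general $\lambda$? And are the inner products of Kazhdan–Lusztig basis vectors the Poincaré polynomials of suitable perverse sheaves on these intersections?

### Previous results

- For hooks and two-row shapes, the components are smooth iterated bundles, and the inner products are the Poincaré polynomials of their intersections [Va, Fu]. Stroppel and Webster [SW] related the two-row intersections to Khovanov's arc algebras. Fung showed that for $\lambda=(2,2,1,1)$ even intersection cohomology gives the wrong inner product.
- Fresse and Melnikov [FM1] classified the shapes all of whose components are smooth.
- If $N^2=0$, all components are normal and Cohen–Macaulay with rational singularities (Perrin–Smirnov [PS]), and have affine pavings (Fresse–Melnikov [FM2]).
- Recent work such as [KP, ST] concerns particular families of smooth components.

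To our knowledge, no component in type A was known to be non-normal, non-Cohen–Macaulay, or without an affine paving.

### New results

**Theorem A (universality).** *Let $Z$ be any variety over $\mathbb Q$. There is an $r$ such that, for every $\lambda\supseteq(3^r)$, some component $K$ of $\mathcal B_\lambda$ has the following property: every simple subquotient of $H_c^*(Z)$ is, up to Tate twist, a subquotient of $H^*(K)$.*

*This holds both for rational mixed Hodge structures and for $\ell$-adic representations of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$. For $\lambda=(3^r)$, it also holds with $K$ replaced by the intersection of two components.*

*In particular, some components with $N^3=0$ have nonzero odd cohomology and no affine paving.*

**Theorem B (singularities).**

1. *If $\lambda\supseteq(3^9)$, some component of $\mathcal B_\lambda$ is not normal, not seminormal, and not Cohen–Macaulay.*
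2. *If $\lambda\supseteq(7^5)$, the normalization of some component does not have rational singularities.*

*The same failures occur for orbital varieties, and for conormal varieties of Schubert varieties, in type A.*

By [PS, FM2], three columns is the least possible number in Theorems A and B(1).

Now let $\{c_x\}$ be the Kazhdan–Lusztig basis of the irreducible Hecke module attached to $\lambda$, with parameter $v$. Its indexing and its invariant form are recalled in §7. Each index $x$ determines a component $K_x$ and the intersection complex $IC_x$ of a Schubert variety in the flag variety $\mathcal B$. Regard $\mathcal B_\lambda$ as a fiber of the moment map of $T^*\mathcal B$. Put $d=\dim\mathcal B_\lambda$ and
$$S_x=SS(IC_x)\cap\mathcal B_\lambda,\qquad \mathcal P_{x,y}=\mu hom(IC_x,IC_y)|_{\mathcal B_\lambda}[d].$$
Here $SS$ is singular support and $\mu hom$ is the microlocal Hom of [KS]. The set $S_x$ is a union of components, one of which is $K_x$.

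**Theorem C (inner products).**

1. *For every $\lambda$, the complex $\mathcal P_{x,y}$ is a perverse sheaf supported in $S_x\cap S_y$. On a dense open subset of $K_x$ we have $\mathcal P_{x,x}\cong\mathbb Q[d]$.*
2. *For every $\lambda$,*
$$\langle c_x,c_y\rangle=\sum_i\dim H^i(\mathcal B_\lambda,\mathcal P_{x,y})\,v^i.$$
3. *For $\lambda=(3^6)$, there are three components meeting pairwise in codimension one. For two of them, $\dim(K_x\cap K_y)=d-1$ although $v^{d-1}$ does not occur in $\langle c_x,c_y\rangle$.*

Part 2 answers Fung's second question in a modified form. He suggested semisimple perverse sheaves on $K_x\cap K_y$. We do not prove semisimplicity, and our bound on the support is $S_x\cap S_y$. One has $S_x=K_x$ when $SS(IC_x)$ is irreducible, but not always [Wi].

Part 3 shows that the intersection cohomology of $K_x\cap K_y$ is not even a lower bound for the inner product. It also shows directly that the graph of codimension-one intersections need not be the Kazhdan–Lusztig graph (compare [KL, 6.3]), since the latter is bipartite.

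### Method and sources

We find an open subset of a rectangular Springer fiber that contains the conormal variety of the solvability locus of any Schubert problem on a Grassmannian. We then realize arbitrary unions of such loci inside torus fixed sets.

The open subset is a form of the lattice description of Lusztig [Lu] and Mirković–Vybornov [MV]. The discriminants in §3 were suggested by the example of Kashiwara and Saito [KSa]. The hexagons in §4 are the switching components of discrete tomography. Section 5 uses the von Staudt–Mnëv encoding of equations [Mn], in the spirit of Belkale and Brosnan [BB].

## 2. Conormal varieties inside Springer fibers

Let $H=\mathbb C^r$ and $V=H[t]/t^mH[t]$, and let $N$ be multiplication by $t$. Thus $\lambda=(m^r)$. Put $X=Fl(H)^m$, so that
$$\dim X=m\binom r2=\dim\mathcal B_\lambda.$$
Identify $T^*Fl(H)$ with the pairs $(F,a)$ such that $aF^i\subset F^{i-1}$ for all $i$. For $\xi\in\mathfrak{gl}(H)$, the covector $a$ takes the value $\operatorname{tr}(a\xi)$ on the tangent vector $\xi\cdot F$. Define
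$$\Lambda=\{(F_k,a_k)_{k=1}^m\in T^*X:\ (t-a_1)\cdots(t-a_m)=t^m\}.$$

The group $GL(H)\times\mathbb G_m$ acts on $V$, with $s\in\mathbb G_m$ acting by $f(t)\mapsto f(t/s)$. It rescales $N$, so it acts on $\mathcal B_\lambda$. Being connected, it preserves every component.

**Lemma 2.1.** *$\Lambda$ is equivariantly isomorphic to an open subset of $\mathcal B_\lambda$, where $\mathbb G_m$ acts on $\Lambda$ by scaling covectors.*

*Proof.* Identify $N$-stable subspaces of $V$ with submodules of $H[t]$ containing $t^mH[t]$. Given a point of $\Lambda$, put
$$p_k=(t-a_1)\cdots(t-a_k),\qquad L_k=p_kH[t].$$
Multiplication by $p_{k-1}$ identifies $H$ with $L_{k-1}/L_k$, and $t$ acts there as $a_k$. The flags $F_k$ therefore refine $L_m\subset\dots\subset L_0$ to a point of $\mathcal B_\lambda$. This point lies in the open set where, for every $k$, the member $L_k$ of codimension $kr$ is complementary to the polynomials of degree less than $k$.

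Conversely, on that open set there is a unique monic matrix polynomial $p_k$ of degree $k$ with $p_kH\subset L_k$. Comparing codimensions gives $L_k=p_kH[t]$. The inclusion $L_k\subset L_{k-1}$ gives $p_k=p_{k-1}(t-a_k)$ for a unique $a_k$, and $p_m=t^m$. The remaining members of the flag give the $F_k$.

These constructions are inverse morphisms. The substitution $t\mapsto t/s$ replaces $a_k$ by $sa_k$. ∎

We henceforth regard $\Lambda$ as a subset of $\mathcal B_\lambda$. Its zero section $X$ is a component of $\mathcal B_\lambda$. Since $X=\Lambda^{\mathbb G_m}$ is projective, it is open and closed in $\mathcal B_\lambda^{\mathbb G_m}$.

For a closed subvariety $Y\subset X$, let $\operatorname{Con}(Y)\subset T^*X$ be the closure of the conormal bundle of its smooth locus. For $E\subset H$, let $P_E\subset GL(H)$ be the stabilizer of $E$.

**Lemma 2.2.** *Let $Y\subset X$ be closed, irreducible and $GL(H)$-stable. Suppose that for general $F\in Y$ there is a subspace $E\subset H$ such that $T_FY$ contains the tangent space to the orbit $P_E^m\cdot F$. Then there is a component $K_Y$ of $\mathcal B_\lambda$ with*
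$$K_Y\cap\Lambda=\operatorname{Con}(Y),\qquad K_Y\cap X=Y.$$
*In particular, $Y$ is open and closed in $K_Y^{\mathbb G_m}$.*

*Proof.* Let $(a_k)$ be a conormal vector at such an $F$. Invariance under $GL(H)$ gives $\sum a_k=0$. Each $a_k$ annihilates $\operatorname{Lie}P_E$, so $a_kH\subset E\subset\ker a_k$. Hence all products $a_ka_l$ vanish, and $\prod(t-a_k)=t^m$.

Thus $\operatorname{Con}(Y)$ is a closed irreducible subset of $\Lambda$ of dimension $\dim X=\dim\mathcal B_\lambda$. Let $K_Y$ be its closure. ∎

A **Schubert locus of rank $e$** is a nonempty set of the form
$$Y=\{F\in X:\ \text{some }E\in Gr(e,H)\text{ satisfies }\dim(E\cap F_k^i)\ge\rho_{k,i}\text{ for all }k,i\},$$
where the $\rho_{k,i}$ are nonnegative integers.

**Corollary 2.3.** *Lemma 2.2 applies to every Schubert locus.*

*Proof.* The set $Y$ is closed because the Grassmannian is projective. For fixed $E$, the admissible $F$ form a product of Schubert varieties, which is irreducible and $P_E^m$-stable. The set $Y$ is the union of the $GL(H)$-translates of this product. ∎

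## 3. Singularities

We prove Theorem B for rectangles here. Larger shapes are treated in §6.

### 3.1. The discriminant of a triple ratio

Take $m=3$ and $r=3b$. Put $A_k=F_k^b$ and $C_k=H/F_k^{2b}$, and let $\phi_{lk}:A_k\to C_l$ be the natural maps. Consider the open subset of $X$ where $H=A_1\oplus A_2\oplus A_3$ and the five maps $\phi_{31},\phi_{32},\phi_{12},\phi_{13},\phi_{23}$ are invertible. On it, define
$$g(F)=\phi_{31}^{-1}\phi_{32}\phi_{12}^{-1}\phi_{13}\phi_{23}^{-1}\phi_{21}\in\operatorname{End}(A_1).$$
Let $\chi(F)\in\mathbb A^b$ be the characteristic polynomial of $g(F)$.

The map $\chi$ has a section $\sigma$. Take $H=(\mathbb C^b)^3$ with summands $A_k$, and let $F_l^{2b}$ be the kernel of the $l$-th block row of
$$\begin{pmatrix}0&1&1\\ g&0&1\\ 1&1&0\end{pmatrix},$$
where $g$ is a companion matrix. The successive quotients of these partial flags are trivial bundles over $\mathbb A^b$, so the flags can be completed algebraically. It follows that $\chi$ is smooth on a $GL(H)$-stable open set $X^\circ$ containing the image of $\sigma$. We restrict $\chi$ to $X^\circ$.

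Let $\Delta\subset\mathbb A^b$ be the discriminant hypersurface.

**Lemma 3.1.** *Lemma 2.2 applies to the closure $Y$ of any irreducible component of $\chi^{-1}(\Delta)$.*

*Proof.* The variety $Y$ is $GL(H)$-stable. For general $F\in Y$, the polynomial $f=\chi(F)$ has one double root $\zeta$ and otherwise simple roots. Then
$$T_f\Delta=\{\dot f:\dot f(\zeta)=0\}.$$
Choose a $\zeta$-eigenline $\ell_1\subset A_1$ of $g(F)$. Transport it by the five isomorphisms to lines $\ell_k\subset A_k$ and $\ell'_k\subset C_k$, and put $E=\ell_1\oplus\ell_2\oplus\ell_3$. Then $E\cap A_k=\ell_k$, and the image of $E$ in $C_k$ is $\ell'_k$.

For $F'\in X^\circ\cap(P_E^3\cdot F)$, the corresponding intersections and images are still lines. Hence $E\cap A_1'$ is an eigenline of $g(F')$, and its eigenvalue $\zeta(F')$ is a regular function of $F'$. Differentiating $\chi(F')(\zeta(F'))=0$ at $F$ gives
$$\dot f(\zeta)=-f'(\zeta)\dot\zeta=0.$$
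So the orbit is tangent to $Y$ at $F$. ∎

Since $\chi$ is smooth, the conormal variety of $\chi^{-1}(\Delta)$ is the smooth base change $X^\circ\times_{\mathbb A^b}\operatorname{Con}(\Delta)$.

### 3.2. A non-normal component

Take $b=3$. Translating the roots identifies $\Delta$ with the product of $\mathbb A^1$ and the cuspidal curve of cubics
$$z^3+pz+q=(z-s)^2(z+2s),\qquad (p,q)=(-3s^2,2s^3).$$
The cusp is unibranch, so exactly one component of $\chi^{-1}(\Delta)$ passes through $\sigma(z^3)$. Let $Y$ be its closure.

The conormal vectors of the curve are $u(s\,dp+dq)$. Thus, near $\sigma(z^3)$, the component $K_Y\subset\mathcal B_{(3^9)}$ maps smoothly onto a neighborhood of the origin in $\operatorname{Spec}R$, where
$$R=\mathbb C[s^2,s^3,u,us].$$
We have $s^2,s^3\in R$ but $s\notin R$, so $R$ is neither normal nor seminormal. Away from the origin, $\operatorname{Spec}R$ is isomorphic to $\mathbb A^2\setminus\{0\}$. It is therefore regular in codimension one, and by Serre's criterion it is not Cohen–Macaulay at the origin. All three failures pass to $K_Y$.

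### 3.3. A triangle of components

Take $b=2$ and write $\chi=z^2+pz+q$. Let $Y$ be the closure of the component of $\{p^2=4q\}$ through $\sigma(z^2)$. Let $Y'$ be the Schubert locus $\{F_1^2\cap F_2^4\ne0\}$. On $X^\circ$ it is given by $\det\phi_{21}=0$, that is, by $q=0$.

The component $X$ meets $K_Y$ and $K_{Y'}$ in the divisors $Y$ and $Y'$. Near $\sigma(z^2)$, these divisors are smooth and tangent along the codimension-two locus $p=q=0$. Their conormal bundles agree over that locus, so $K_Y\cap K_{Y'}$ has dimension $\dim X-1$. This proves the first assertion of Theorem C(3).

### 3.4. A non-rational singularity

Take $m=7$ and $r=5$. Put
$$\widetilde Y=\{(E,F)\in Gr(2,5)\times X:\ E\cap F_k^3\ne0\text{ for all }k\},$$
and let $\pi:\widetilde Y\to Y$ be the projection onto the corresponding Schubert locus.

The variety $\widetilde Y$ fibers over $Gr(2,5)$ with fiber a product of seven Schubert divisors. It is therefore normal, of dimension $\dim X-1$. Distinct planes $E$ give distinct irreducible divisors in $Fl(H)$. So the $F$ admitting two different $E$ form a set of dimension at most $12+\dim X-14$, and $\pi$ is birational.

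Choose $F_1,\dots,F_5$ general and $F_6=F_7=F_1$. By Kleiman transversality and adjunction, the fiber $C=\pi^{-1}(F)$ is a smooth curve with trivial canonical bundle. Nearby fibers have dimension at most one, so $R^2\pi_*$ of the ideal sheaf of $C$ vanishes near $F$. Hence $R^1\pi_*\mathcal O_{\widetilde Y}$ surjects onto $H^1(C,\mathcal O_C)\ne0$. Since $\widetilde Y$ is normal, this sheaf injects into $R^1$ of the structure sheaf of any resolution dominating $\widetilde Y$. So the normalization $Y^\nu$ does not have rational singularities.

Over an affine open $Y_0\subset Y$, the normalization of $\operatorname{Con}(Y)$ is an affine $\mathbb G_m$-variety. Its ring of invariants is normal and finite over $\mathcal O(Y_0)$. It has the same fraction field as $\mathcal O(Y_0)$, because $\operatorname{Con}(Y)$ is generically a vector bundle over $Y$. So the quotient is $Y_0^\nu$.

By Boutot's theorem [Bo], reductive quotients preserve rational singularities. Hence the normalization of $K_Y$ does not have rational singularities.

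## 4. Unions of Schubert loci as fixed loci

The following proposition is the main step toward Theorem A.

**Proposition 4.1.** *Let $Y_1,\dots,Y_q\subset Fl(U)^3$ be Schubert loci of the same rank $e$. There are an integer $s$ and a Schubert locus $Y\subset Fl(H)^3$, with $H=U\oplus\mathbb C^{6s}$, having the following property. Let $T=\mathbb G_m^{6s}$ scale the coordinates of the second summand. For every nonempty $J\subset\{1,\dots,q\}$, the union $\bigcup_{j\in J}Y_j$ is isomorphic to an open and closed subset of $Y^T$.*

*Proof.* **Step 1: inequalities.** Let $\rho^j_{k,i}$ be the numbers defining $Y_j$. Given $F\in Fl(U)^3$, consider the following system in unknowns $E\in Gr(e,U)$ and $x_0,\dots,x_q\in\{0,1\}$:
$$\dim(E\cap F_k^i)-\sum_{j=1}^q\rho^j_{k,i}x_j\ge0\quad\text{for all }k,i,\tag{1}$$
$$\sum_{j\in J}x_j+(q-|J|)x_0\ge1,\qquad -x_0\ge0.\tag{2}$$
Conditions (2) say that $x_0=0$ and that $x_j=1$ for some $j\in J$. Since all $\rho^j_{k,i}\ge0$, the system is solvable exactly when $F\in\bigcup_{j\in J}Y_j$. The variable $x_0$ serves to make the number of terms independent of $J$.

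Give the inequalities colors in $\mathbb Z/3$. Those in (1) have color $k$, and those in (2) have color $1$.

**Step 2: one occurrence per color.** Write integer multiples of variables as repeated terms with coefficients $\pm1$, and let $M$ be the total number of these terms. Introduce copies $x_{j,l}$ of $x_j$, for $l\in\mathbb Z/3M$. Force them to be equal by the inequalities
$$x_{j,l+1}-x_{j,l}\ge0,\quad\text{of color }l\bmod3.$$
In these, $x_{j,l}$ occurs once in color $l$ and once in color $l-1$. Replace the occurrences of $x_j$ in the original inequalities of color $k$ by distinct copies $x_{j,l}$ with $l+1\equiv k\pmod 3$.

Rename the variables $y_1,\dots,y_s$. Every inequality of color $k$ now has the form
$$\dim(E\cap F_k^i)+\sum_{p\in S^+}y_p-\sum_{p\in S^-}y_p\ge\beta,\tag{3}$$
with $i=0$ if $E$ does not occur. Each variable occurs at most once in each color. The number $s$ and the list of numerical data $(k,i,|S^+|,|S^-|,\beta)$ do not depend on $J$. Order the inequalities of each color by weakly increasing $i$, independently of $J$.

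**Step 3: the flags.** Give $\mathbb C^{6s}$ the basis $h_{p,l}$, with $1\le p\le s$ and $l\in\mathbb Z/6$. Thus each variable has a hexagon of basis vectors. Build a complete flag $\widehat F_k$ in $H$ by adding the following, one dimension at a time.

- **(a)** The pairs $h_{p,2k},h_{p,2k+1}$, for $p=1,\dots,s$.
- **(b)** For each inequality (3) of color $k$, in order:
  - the unused steps of $F_k$ up to $F_k^i$;
  - the vectors $h_{p,2k+2}$ for $p\in S^+$ and $h_{p,2k+5}$ for $p\in S^-$ (call the subspace now reached the *checkpoint* of this inequality);
  - the vectors $h_{p,2k+5}$ for $p\in S^+$ and $h_{p,2k+2}$ for $p\in S^-$.
- **(c)** The remaining steps of $F_k$, and the unused vectors $h_{p,2k+2},h_{p,2k+5}$.
- **(d)** The pairs $h_{p,2k+3},h_{p,2k+4}$, for $p=s,\dots,1$.

The map $F\mapsto\widehat F$ identifies $Fl(U)^3$ with a connected component of $(Fl(H)^3)^T$. This component depends on $J$, but the dimensions of the checkpoints do not.

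Put $r=\dim H$. Define $Y$ by asking for a subspace $\widehat E$ of dimension $e+3s$ satisfying, for all $k$ and $1\le p\le s$,
$$\dim(\widehat E\cap\widehat F_k^{2p})\ge p,\qquad \dim(\widehat E\cap\widehat F_k^{r-2p})\ge e+3s-p,\tag{4}$$
and, for each inequality (3),
$$\dim(\widehat E\cap\widehat F_k^{\,a})\ge s+c+|S^-|+\beta.\tag{5}$$
Here $a$ is the dimension of its checkpoint, and $c$ is the number of variables in the earlier inequalities of color $k$. These conditions make sense for arbitrary triples of flags in $H$, and they do not depend on $J$.

**Step 4: the fixed points.** For a triple $\widehat F$ constructed in Step 3, the solutions $\widehat E$ form a projective $T$-variety. By Borel's fixed point theorem, a solution exists if and only if a $T$-stable one does. A $T$-stable $\widehat E$ is the sum of a subspace $E\subset U$ and the span of some of the $h_{p,l}$, which we call *chosen*.

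The three pairs in (a), for $k=1,2,3$, partition each hexagon. So do the three pairs in (d). Summing the first inequality of (4) over $k$ shows that the first $p$ hexagons contain at least $3p$ chosen vectors. Summing the second shows that they contain at most $3p$. Hence all the inequalities in (4) are equalities.

The pairs in (a) and (d) are the six edges of each hexagon, so every edge contains exactly one chosen vector. Thus (4) is equivalent to choosing, in each hexagon, either exactly the even vectors or exactly the odd ones. Write $y_p=1$ in the first case and $y_p=0$ in the second.

Then $\dim E=e$, and the left side of (5) equals
$$s+c+\dim(E\cap F_k^i)+\sum_{p\in S^+}y_p+\sum_{p\in S^-}(1-y_p).$$
So (5) is equivalent to (3). We conclude that $\widehat F\in Y$ if and only if $F\in\bigcup_{j\in J}Y_j$. ∎

## 5. Proof of Theorem A for rectangles

All constructions in this section are defined over $\mathbb Q$. The arguments apply equally to the two cohomology theories.

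### 5.1. Constituents of cohomology

Fix a nonempty projective variety $K$. Call a variety $W$ **controlled** by $K$ if every simple subquotient of $H_c^*(W)$ is a Tate twist of a subquotient of $H^*(K)$. Varieties with affine pavings are controlled. We use three properties.

**(P1)** If two of $W$, a closed subset of $W$, and its complement are controlled, so is the third. An open and closed subset of a controlled variety is controlled.

**(P2)** If $W\times W'$ is controlled and $W'\ne\emptyset$, then $W$ is controlled.

**(P3)** If $W$ is a controlled projective variety with a linearized action of a split torus $T$, then $W^T$ is controlled.

Property (P1) follows from the long exact sequence. Property (P2) follows from the Künneth formula, since the top compactly supported cohomology of $W'$ contains a Tate object.

For (P3), choose a generic cocharacter to reduce to $T=\mathbb G_m$. The projective variety
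$$W_a=\big(W\times(\mathbb A^{a+1}\setminus\{0\})\big)/\mathbb G_m$$
is stratified by the varieties $W\times\mathbb A^i$, so it is controlled. For $2\dim W<j\ll a$, the localization theorem in equivariant cohomology says that restriction
$$H^j(W_a)\longrightarrow H^j(W^T\times\mathbb P^a)$$
is an isomorphism. Taking $j$ of each parity, we obtain a Tate twist of every $H^i(W^T)$ as a summand of the target. This proves (P3).

**Lemma 5.1.** *Let $Y_1,\dots,Y_q$ and $Y$ be as in Proposition 4.1. Every set*
$$A(J,J')=\bigcap_{j\in J}Y_j\setminus\bigcup_{j\in J'}Y_j$$
*is controlled by $Y$ and by $K_Y$.*

*Proof.* By Lemma 2.2, (P3) and (P1), the variety $Y$ is controlled by $K_Y$. By Proposition 4.1 and the same two properties, every union of the $Y_j$ is controlled by $Y$. Hence so is its complement $A(\emptyset,J')$ in $Fl(U)^3$.

Now induct on $|J|$. The set $A(J\cup\{j\},J')$ is closed in $A(J,J')$, with complement $A(J,J'\cup\{j\})$. ∎

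### 5.2. Encoding a variety

By (P1), we may replace $Z$ by the disjoint union of the strata of a stratification by affine varieties. So assume $Z$ is affine.

After adding coordinates $\xi_i$ for intermediate results of computations, $Z$ is defined by equations $\alpha+\beta=\gamma$ and $\alpha\beta=\gamma$, where each of $\alpha,\beta,\gamma$ is $0$, $1$ or a coordinate. These equations express the vanishing of the determinants of
$$\begin{pmatrix}1&0&\alpha\\0&1&\beta\\1&1&\gamma\end{pmatrix}
\quad\text{and}\quad
\begin{pmatrix}1&\alpha&0\\\beta&\gamma&0\\0&0&1\end{pmatrix}.$$

For $\xi\in Z$, form a list $f_1(\xi),\dots,f_n(\xi)\in\mathbb C^4$ consisting of:

- the four standard basis vectors, followed by $(1,1,1,1)$;
- the vector $(1,\xi_i,\xi_i,\xi_i)$ for each $i$;
- the vector $(1,w)$ for each row $w$ of each of these matrices.

We claim that the configurations in $(\mathbb P^3)^n$ projectively equivalent to such a list are defined by the vanishing and nonvanishing of $4\times4$ determinants.

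First require that the first five points be in general position, and normalize them as above. Then require each later point to have nonzero first coordinate, and scale that coordinate to $1$. Every minor of the resulting coordinate matrix is, up to sign, a $4\times4$ determinant, because the standard basis is in the list.

Using the vector $(1,1,1,1)$ and the first coordinates, minors of size at most two express each of these conditions:

- a coordinate of a point is zero;
- two coordinates of one point agree;
- two points have the same $i$-th coordinate.

Such conditions force the list to have the stated form. Minors of size three then impose the equations of $Z$. This proves the claim.

### 5.3. From configurations to flags

Let $U=\mathbb C^n$, and note that $n\ge5$. We use two families of Schubert loci of rank $4$ in $Fl(U)^3$.

For $0<i<n$, put $a=\min(i,4)$ and impose
$$\dim(E\cap F_1^i)\ge a,\qquad\dim(E\cap F_2^{n-i})\ge5-a.$$
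This locus is $\{F_1^i\cap F_2^{n-i}\ne0\}$. The complement of all these loci consists of the triples with $F_1$ and $F_2$ opposite. There $U$ is the direct sum of the lines $\ell_i=F_1^i\cap F_2^{n+1-i}$.

For a four-element set $I\subset\{1,\dots,n\}$, impose $E\cap F_3^{n-4}\ne0$ and, for all $i$,
$$\dim(E\cap F_1^i)\ge|I\cap[1,i]|,\qquad \dim(E\cap F_2^{n-i})\ge|I\cap[i+1,n]|.$$
When $F_1$ and $F_2$ are opposite, the displayed conditions force $E=\bigoplus_{i\in I}\ell_i$. The locus then says that the images of these four lines in $U/F_3^{n-4}$ are dependent.

Let $A$ be the set of triples with $F_1,F_2$ opposite for which the images of the $\ell_i$ form a configuration as in §5.2. By the claim, $A$ has the form $A(J,J')$ for these Schubert loci. Moreover,
$$A\cong Z\times PGL_n\times Fl(\mathbb C^{n-4})\times Fl(\mathbb C^4).\tag{6}$$

To see this, normalize the first five points. This gives an isomorphism $U/F_3^{n-4}\cong\mathbb C^4$, unique up to a scalar. It determines $\xi\in Z$ and vectors in the $\ell_i$ mapping to the $f_i(\xi)$, hence a basis of $U$ up to a common scalar. In that basis, $F_3^{n-4}$ is the kernel of the matrix $(f_1(\xi),\dots,f_n(\xi))$. Projection to the last $n-4$ coordinates identifies this kernel with $\mathbb C^{n-4}$. The rest of $F_3$ consists of arbitrary flags in the kernel and the quotient. This proves (6).

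By Lemma 5.1 and (P2), $Z$ is controlled both by $K_Y$ and by $Y=K_Y\cap X$. This is the main assertion of Theorem A for $\lambda=(3^r)$.

Finally, take $Z$ to be an elliptic curve. Then $H^*(K_Y)$ has a non-Tate constituent, so $K_Y$ has no affine paving. A generic cocharacter of $GL(H)\times\mathbb G_m$ has distinct weights on $V$, and hence finitely many fixed points on $K_Y$. If the odd cohomology of $K_Y$ vanished, its equivariant cohomology would be free. It would then surject onto $H^*(K_Y)$ and inject into the equivariant cohomology of this finite set, making $H^*(K_Y)$ Tate. So $K_Y$ has nonzero odd cohomology.

## 6. Larger shapes

Let $\mu=(m^r)\subseteq\lambda$ and $n'=mr$. Let $V'$ be the intersection of $\ker N^m$ with the sum of the first $r$ Jordan blocks. It has type $\mu$. Fix a component $K'$ of $\mathcal B_\mu$.

**Lemma 6.1.** *There is a component $K$ of $\mathcal B_\lambda$ with the following properties. The subset $K^\circ\subset K$ where $N|_{F^{n'}}$ has type $\mu$ is open and contains flags with $F^{n'}=V'$. On $K^\circ$, the map $F\mapsto(F^j)_{j\ge n'}$ is an étale locally trivial fibration onto its image, with fiber $K'$.*

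*Proof.* Stratify a Springer fiber by the Jordan types of all the restrictions $N|_{F^j}$. The components are exactly the closures of the strata [Spa].

Let $S$ be the variety of $N$-stable chains $(F^j)_{j\ge n'}$ with $F^{n'}$ of type $\mu$. The flags of $\mathcal B_\lambda$ lying over $S$ form a locally trivial fibration with fiber $\mathcal B_\mu$. Its structure group, the centralizer of $N|_{V'}$, preserves the strata of $\mathcal B_\mu$.

Choose a chain starting at $V'$, and let $S_0\subset S$ consist of the chains with the same Jordan types. The subfibration over $S_0$ whose fiber is the stratum of $K'$ is a stratum of $\mathcal B_\lambda$. Let $K$ be its closure. Then $K^\circ$ is the subfibration with fiber $K'$ over the closure of $S_0$ in $S$. It is locally closed and dense in $K$, hence open. ∎

Restricting to the smooth locus of the base proves Theorem B for all the stated shapes.

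For Theorem A, take $K'=K_Y$. Extend the action of $T\times\mathbb G_m$ from $V'$ to $V$, diagonally in a Jordan basis and rescaling $N$. Add a factor $\mathbb G_m$ scaling the Jordan blocks after the first $r$. No weight of the resulting torus occurs in both $V'$ and $V/V'$. So $F^{n'}=V'$ is an open and closed condition on fixed flags.

By Lemma 6.1 and Borel's theorem, the fixed locus in $K$ has an open and closed subset $K_Y^{T\times\mathbb G_m}\times W$ with $W\ne\emptyset$. Hence $Y^T$ is controlled by $K$. The proof of Lemma 5.1 uses only this fact, so $Z$ is controlled by $K$. This completes Theorem A.

For the last sentence of Theorem B, let $\mathfrak n$ be the nilradical of a Borel subalgebra. The variety $\{g\in GL(V):g^{-1}Ng\in\mathfrak n\}$ maps smoothly, with connected fibers, onto both $\mathcal B_\lambda$ and the set of elements of $\mathfrak n$ of type $\lambda$. So the components of the latter, the orbital varieties, have the same singularities as the components of $\mathcal B_\lambda$, up to smooth factors. The statement about conormal varieties follows from (7) below.

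## 7. Kazhdan–Lusztig inner products

### 7.1. The cell module

Let $G=GL(V)$ and identify $\mathfrak g^*$ with $\mathfrak g$ by the trace form. Let $\Phi:T^*\mathcal B\to\mathfrak g$ be the moment map, so that $\mathcal B_\lambda=\Phi^{-1}(N)$.

Let $P$ be the stabilizer of the partial flag $F_i=\ker N^i$. Choose a Borel subgroup $B\subset P$. Let $\mathfrak u$ be the nilradical of $\operatorname{Lie}P$, and $w_P$ the longest element of the Weyl group of $P$. The orbit $P\cdot N$ is open in $\mathfrak u$, and
$$d=\ell(w_P)=\dim P-\dim B=\dim\mathcal B-\dim\mathfrak u.$$

Write $X_x=\overline{BxB}/B$. The right cell $\mathcal C$ of $w_P$ consists of the permutations $x$ of Robinson–Schensted shape $\lambda$ for which $X_x$ is $P$-stable. Its cell module is irreducible over $\mathbb Q(v)$, with basis $\{c_x\}_{x\in\mathcal C}$ [KL]. By Steinberg [St], the components of $\mathcal B_\lambda$ are the varieties $K_x=\operatorname{Con}(X_x)\cap\Phi^{-1}(N)$ for $x\in\mathcal C$, and
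$$\operatorname{Con}(X_x)\cap\Phi^{-1}(P\cdot N)\cong P\times^{Z_G(N)}K_x.\tag{7}$$
Inversion converts these conventions to the left cells used in [Fu].

Write $C'_xC'_y=\sum_w h_{x,y,w}C'_w$ for multiplication in the Kazhdan–Lusztig basis. Let $*$ be the anti-involution $C'_w\mapsto C'_{w^{-1}}$.

On the right ideal spanned by the $C'_x$ with $x\le_Rw_P$, pair $a$ and $b$ by taking the coefficient of $C'_{w_P}$ in $ba^*$. This form is symmetric and invariant. It vanishes when $b=C'_y$ with $y\notin\mathcal C$, because those elements span a right ideal. It therefore descends to the cell module:
$$\langle c_x,c_y\rangle=h_{y,x^{-1},w_P}.\tag{8}$$
Its value at $(c_{w_P},c_{w_P})$ is the Poincaré polynomial of $K_{w_P}=P/B$, centered at degree zero. The invariant form is unique up to a scalar, so (8) is Fung's form with this normalization.

### 7.2. Microlocal tools

For a closed submanifold $M$, let $\mu_M$ denote microlocalization along $M$. For constructible complexes, $\mu hom(\mathcal F,\mathcal G)$ is the microlocalization of $\mathcal G\boxtimes\mathbb D\mathcal F$ along the diagonal. All functors are derived. We use the following results of [KS].

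- **(M1)** If $f$ is smooth and maps $M'$ isomorphically onto $M$, then $\mu_{M'}f^!\mathcal F\cong\iota_*\mu_M\mathcal F$, where $\iota$ is the induced inclusion of conormal bundles [Proposition 4.3.5].
- **(M2)** For the projection $p:G\times\mathcal B\to G$, the complex $\mu_{\{1\}}p_*\mathcal F$ is the direct image of $\mu_{\{1\}\times\mathcal B}\mathcal F$ under $\mathfrak g\times\mathcal B\to\mathfrak g$ [Proposition 4.3.4].
- **(M3)** The support of $\mu_M\mathcal F$ lies in $SS(\mathcal F)$, and that of $\mu hom(\mathcal F,\mathcal G)$ lies in $SS(\mathcal F)\cap SS(\mathcal G)$ [Corollary 5.4.10]. For proper $f$, every covector in $SS(f_*\mathcal F)$ pulls back, at some point of the fiber, to a covector in $SS(\mathcal F)$ [Proposition 5.4.4].
- **(M4)** If $\mathcal F$ and $\mathcal G$ are perverse on $\mathcal B$, then $\mu hom(\mathcal F,\mathcal G)[\dim\mathcal B]$ is perverse [Corollary 10.3.20].

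**Lemma 7.1.** *If $w\in G\setminus P$, the covector $N\in T_1^*G$ does not lie in $SS(IC(\overline{PwP}))$.*

*Proof.* Put $D_i=F_i+wF_i$. Let $Q$ be the stabilizer of the partial flag $D$, and let $O_1$ and $O_2$ be the $G$-orbits of $(F,D)$ and $(D,wF)$. Define
$$\Gamma=\{(D',g)\in G/Q\times G:\ (F,D')\in\overline{O_1},\ (D',gF)\in\overline{O_2}\}.$$
This is a locally trivial fibration over $\overline{P\cdot D}$ with fiber $\overline{QwP}$, so it is irreducible. On $\Gamma$ we have $D'_i\supset F_i+gF_i$.

Consider the open subset where these inclusions are equalities and the two pairs lie in $O_1$ and $O_2$. It contains $(D,w)$. On it,
$$F_i+gF_j=D'_i+gF_j\quad(i\le j),\qquad F_i+gF_j=F_i+D'_j\quad(i\ge j).$$
All these dimensions are thus the same as for $g=w$, so $g\in PwP$. Conversely, each $g\in PwP$ determines a unique $D'$. Hence $\Gamma\to\overline{PwP}$ is proper and birational. By the decomposition theorem [BBD], $IC(\overline{PwP})$ is a summand of the direct image of $IC(\Gamma)$.

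Suppose the lemma fails. By (M3), the covector $(0,N)$ lies in $SS(IC(\Gamma))$ at some point $(D',1)$. Locally over $G/Q$, the complex $IC(\Gamma)$ is an external product whose second factor is equivariant for left multiplication by $Q$. Therefore $N$ annihilates the Lie algebra of the stabilizer of $D'$.

This means that $ND'_i\subset D'_{i-1}$, so $D'_i\subset\ker N^i=F_i$. Comparing dimensions gives $F_i+wF_i=F_i$ for all $i$. Then $w\in P$, a contradiction. ∎

### 7.3. Proof of Theorem C

Put $\mathcal M=\mu hom(IC_x,IC_y)$.

**Part 1.** The singular supports of $IC_x$ and $IC_y$ are unions of conormal varieties of $P$-orbit closures. They therefore lie in $\Phi^{-1}(\mathfrak u)$. By (M3) and (M4), $\mathcal M[\dim\mathcal B]$ is a $P$-equivariant perverse sheaf supported on their intersection.

Over the open orbit $P\cdot N\subset\mathfrak u$, it is locally the external product of a constant sheaf with its restriction to $\mathcal B_\lambda$. Since $\dim\mathcal B-\dim\mathfrak u=d$, the complex $\mathcal P_{x,y}$ is perverse, with support in $S_x\cap S_y$.

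Near the open $P$-orbit in $X_x$, the complex $IC_x$ is the shifted constant sheaf of that orbit. There $\mu hom(IC_x,IC_x)$ is the constant sheaf of the orbit's conormal bundle, which meets $K_x$ in a dense open set.

**Part 2.** Define $f:G\times\mathcal B\to\mathcal B\times\mathcal B$ by $f(g,b)=(gb,b)$, and put
$$\mathcal A=p_*f^!(IC_y\boxtimes IC_x).$$
The map $f$ is smooth of relative dimension $\dim B$, and it identifies $\{1\}\times\mathcal B$ with the diagonal. The induced inclusion of conormal bundles is the usual embedding $T^*\mathcal B\subset\mathfrak g\times\mathcal B$. Since $IC_x$ is self-dual, (M1) and (M2) give $\mu_{\{1\}}\mathcal A\cong\Phi_*\mathcal M$. By proper base change,
$$R\Gamma(\mathcal B_\lambda,\mathcal P_{x,y})\cong(\mu_{\{1\}}\mathcal A)_N[d].\tag{9}$$

The map $[g_1,g_2]\mapsto(g_1g_2,g_2^{-1}B)$ identifies $\overline{ByB}\times^B\overline{Bx^{-1}B}$ with $f^{-1}(X_y\times X_x)$. Under this identification, $p$ is multiplication. Convolution of intersection complexes realizes multiplication of the $C'_w$ [Spr], so
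$$\mathcal A\cong\bigoplus_w h_{y,x^{-1},w}\cdot IC(\overline{BwB})[\dim B],$$
where a Laurent polynomial records the multiplicities of shifts.

The complex $\mathcal A$ is $P\times P$-equivariant, so every support that occurs is the closure of a $P$-double coset. By Lemma 7.1 and (M3), only $w=w_P$ contributes to (9).

For this term, $IC(P)[\dim B]=\omega_P[-d]$, where $\omega_P$ is the dualizing complex of $P$. The microlocalization $\mu_{\{1\}}\omega_P$ is the constant sheaf, in degree zero, on $(\operatorname{Lie}P)^\perp=\mathfrak u$. Hence (9) has Poincaré polynomial $h_{y,x^{-1},w_P}$. By (8), this equals $\langle c_x,c_y\rangle$.

**Part 3.** Among the three components in §3.3, choose two, $K_x$ and $K_y$, with $\ell(x)\equiv\ell(y)\pmod2$. The structure constants satisfy
$$h_{y,x^{-1},w}\in v^{\ell(x)+\ell(y)+\ell(w)}\,\mathbb Z[v^2,v^{-2}].$$
So every exponent in $\langle c_x,c_y\rangle$ is congruent to $d$ modulo $2$, and $v^{d-1}$ does not occur. ∎
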